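\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{Fourier Decay of Invariant Measures for Analytic Maps}
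\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a real analytic map in any dimension and an arbitrary ergodic measure whose compact support avoids the critical set. We show that the law of an analytic observable is a Rajchman measure unless some linear coordinate of the observable satisfies a linear recurrence along unstable manifolds. The proof requires no uniform hyperbolicity, conformality or Gibbs property. In particular, every ergodic measure of positive entropy is Rajchman for all real H\'enon maps and for the standard map at every nonzero parameter. For analytic solenoidal skew products, we determine exactly when all such measures are Rajchman.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a real analytic manifold, $T:M\to M$ a real analytic map, and $\mu$ an ergodic $T$-invariant probability measure. We assume throughout that $\supp\mu$ is compact and contains no critical point of $T$. If $T$ is not injective on $\supp\mu$, we work in the natural extension. Almost every point $x$ has a Pesin unstable manifold $W^u(x)$, which carries a conditional measure $\mu^u_x$.

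Let $\Phi:M\to\T^{d_1}\times\R^{d_2}$ be real analytic; the main example is the identity. Write $\e(u)=e^{2\pi iu}$ and
$$
\widehat{\Phi_*\mu}(\zeta)=\int \e(\zeta\cdot\Phi)\,d\mu,
\qquad \zeta\in\Z^{d_1}\times\R^{d_2}.
$$
The measure $\Phi_*\mu$ is \emph{Rajchman} if this tends to zero as $|\zeta|\to\infty$.

For $\theta\in\R^{d_1+d_2}\setminus\{0\}$, the function $\theta\cdot\Phi$ is locally defined up to a constant. We call $\theta$ \emph{linearly recurrent} if, for almost every $x$, some nontrivial finite real combination
\begin{equation}\label{eq:rec}
\sum_{j\in\Z}c_j\,\theta\cdot\Phi\circ T^j
\end{equation}
is $\mu_x^u$-almost everywhere constant on a neighbourhood of $x$ in $W^u(x)$. The coefficients may depend on $x$. The set of $x$ admitting such a relation is invariant, so it has measure zero or one.

\begin{theorem}\label{th:main}
Let $|\zeta_i|\to\infty$ and $\zeta_i/|\zeta_i|\to\theta$. If $\theta$ is not linearly recurrent, then $\widehat{\Phi_*\mu}(\zeta_i)\to0$. In particular, $\Phi_*\mu$ is Rajchman if no direction is linearly recurrent.
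\end{theorem}

The exception cannot be removed. For a toral automorphism, the Cayley--Hamilton theorem makes every direction linearly recurrent. If the automorphism is ergodic, Haar measure is its only invariant Rajchman probability measure.

The obstruction can also be stated without unstable manifolds.

\begin{corollary}\label{cor:pinsker}
Suppose that $\Phi:M\to\R^{d_2}$ and that $\Phi_*\mu$ is not Rajchman. Then there are $\theta\neq0$ and functions $c,c_0,\dots,c_k$, measurable for the Pinsker $\sigma$-algebra, with the $c_j$ not all almost everywhere zero, such that
$$
\sum_{j=0}^k c_j\,\theta\cdot\Phi\circ T^j=c\qquad\mu\text{-almost everywhere}.
$$
If $\mu$ has completely positive entropy, these functions are constants.
\end{corollary}

For concrete maps, one can often rule out \eqref{eq:rec} for all measures of positive entropy at once.

\begin{corollary}\label{cor:henon}
Let $T(x,y)=(y,V(y)-bx)$ be either
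\begin{enumerate}
\item a H\'enon map of $\R^2$, where $V$ is a polynomial of degree at least $2$ and $b\ne0$; or
\item the standard map of $\T^2$, where $V(y)=2y+a\sin2\pi y$, $a\neq0$ and $b=1$.
\end{enumerate}
Then every ergodic measure of positive entropy is Rajchman.
\end{corollary}

Next consider the skew products of Leclerc and Ren \cite{LR}. These are analytic maps $T(x,y)=(f(x),g(x,y))$ of $\T\times[-1,1]$ with $f$ expanding and $0<|\partial_yg|<1$. Let $\mathcal S$ be the attractor. Let $\mathrm{id}+\phi$, with $\phi:\T\to\R$ continuous, conjugate $f$ to $x\mapsto bx$.

\begin{corollary}\label{cor:skew}
All ergodic measures of positive entropy on $\mathcal S$ are Rajchman if and only if $f$ is not affine and $\mathcal S$ is not the graph of $a\phi+a'$ for any $a,a'\in\R$.
\end{corollary}

An Anosov diffeomorphism of $\T^d$ is conjugate to a linear automorphism by a homeomorphism $\mathrm{id}+\phi$, with $\phi:\T^d\to\R^d$ continuous \cite{Man}.

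\begin{corollary}\label{cor:anosov}
Let $T$ be an analytic Anosov diffeomorphism of $\T^d$ such that $\theta\cdot\phi$ is nonconstant for every $\theta\ne0$. Then the equilibrium state of every H\"older potential is Rajchman.
\end{corollary}

\begin{remark}
Theorem \ref{th:main} gives no rate, so it does not contain the polynomial bound of \cite{LR}. No rate can hold in this generality. On a horseshoe with a fixed point $p$, there are ergodic measures of positive entropy for which $\mu(B(p,r))$ tends to zero as slowly as one wishes. The averages of $|\widehat\mu|$ over large balls then decay arbitrarily slowly too.
\end{remark}

\subsection{Background and motivation}
Nonlinearity is expected to force Fourier decay of dynamically defined measures. On the line, Bourgain and Dyatlov \cite{BD} proved polynomial decay for Patterson--Sullivan measures. Gibbs and self-conformal measures were then treated in \cite{SS,BS,AHW,BB,ACWW}; see \cite{Ch} for recent work in low regularity. In higher dimensions, Baker, Khalil and Sahlsten \cite{BKS} handled conformal systems with a spectral gap, and a class of carpet-like systems.

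Less is known when a stable direction is present. Leclerc proved polynomial decay in the unstable direction for bunched attractors \cite{Le1}, and for nonlinear area preserving Axiom A maps of surfaces \cite{Le2}. Leclerc and Ren \cite{LR} proved that the SRB measure and the measure of maximal entropy of the skew products above have polynomial decay unless $\mathcal S$ is a horizontal graph. They point out that Gibbs measures are not covered when $f$ is smoothly conjugate, but not equal, to a linear map. Corollary \ref{cor:skew} decides the Rajchman property in that case as well.

These results rely on uniform hyperbolicity and on the product structure of a Gibbs or stationary measure. Theorem \ref{th:main} allows arbitrary ergodic measures, several expansion rates and zero exponents. Its hypotheses on the measure are closer to those of the equidistribution theorems of Host \cite{Ho} and Hochman--Shmerkin \cite{HS}.

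\subsection{Outline of the proof}
We follow the broad scheme of averaging, flattening and separation, which goes back to Kaufman \cite{Ka} and is made systematic in \cite{BKS}.

\step{Flattening.} A typical unstable conditional measure has a large oscillatory integral for only a few phases (Theorem \ref{th:flat}). This is an analogue of Khalil's flattening theorem \cite{Kh}. Our proof combines Erd\H{o}s--Kahane counting with an induction on scales in the spirit of \cite{Do,DJ,BLT}. It uses finite-dimensional spaces of phases, which play the role of polynomials in normal form coordinates \cite{KS}.

\step{Comparison of plaques.} A general measure has no product structure. Still, its past and the next $n$ steps of its future have mutual information $o(n)$. This lets us compare the phases of many unstable plaques on one reference plaque, losing only a subexponential factor in measure (Proposition \ref{pro:compare}). The comparison map need not be smooth, but it becomes approximately smooth once the jets of centre-stable manifolds are added as coordinates. This step was suggested by the templates of Tsujii and Zhang \cite{TZ}, also used in \cite{Le2}.

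\step{Riesz products.} A subexponential loss could destroy one large Fourier coefficient. By invariance, however, a large coefficient biases $\zeta\cdot\Phi\circ T^j$ for every $j$. Riesz products over about $\log|\zeta|$ values of $j$ turn this into an exponential effect, which survives the loss.

\step{An auxiliary polynomial.} We obtain a map $\Psi$ from $M$ to a space of dimension $\dim M+1$ which sends many small plaques approximately onto translates of one another. An auxiliary polynomial, as in \cite{BP}, shows that this is impossible without a linear recurrence.

\subsection{Further discussion}
Does the absence of linearly recurrent directions imply polynomial decay for equilibrium states on hyperbolic sets in every dimension? Our Riesz products need a bias of fixed size, so they do not answer this. We also leave open the case of supports containing critical points.

\step{Structure of the paper.} Section \ref{sec:prelim} collects the facts we need about unstable manifolds. Section \ref{sec:tools} states the two main tools, and Section \ref{sec:reduction} deduces Theorem \ref{th:main} from them. The corollaries are proved in Section \ref{sec:rigidity}, and the tools in Sections \ref{sec:compare} and \ref{sec:flat}.

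\section{Preliminaries}\label{sec:prelim}

\subsection{Setup}
We first make $T$ invertible. Choose an analytic embedding $\iota$ of $M$ in a Euclidean space and consider $(x,w)\mapsto(Tx,\iota(x)+\varepsilon w)$. Distinct points of $\supp\mu$ with the same image are uniformly separated. So for small $\varepsilon$ this map realizes the natural extension on a compact set, near which it is a diffeomorphism onto its image.

We may therefore assume that $T$ is a diffeomorphism from a neighbourhood of $\Lambda=\supp\mu$ onto its image. The results of Pesin theory quoted below involve only such a neighbourhood. So do Lemma \ref{lem:spaces} and Theorem \ref{th:flat}.

If $\mu$ has no positive exponent, every direction is linearly recurrent. Otherwise, let $\chi_{\min}$ be the least positive exponent and set
$$
d=\dim M,\qquad d_u=\dim W^u(x),\qquad h=h_\mu(T),\qquad \chi=\min(1,\chi_{\min}/6).
$$
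Constants denoted by $C$ may change from line to line, but never depend on the large parameter $n$.

\subsection{Unstable discs and plaques}
Let $\B$ be the unit ball of $\C^{d_u}$. Apply the unstable manifold theorem to the holomorphic extension of $T$ in Lyapunov charts, and rescale. This gives a measurable family of holomorphic embeddings $\psi_x$ of $\overline\B$, with $\psi_x(0)=x$, whose real points parametrize local unstable manifolds. The discs are uniformly small, their sizes vary subexponentially along orbits, and
\begin{equation}\label{eq:discs}
T^{-1}\circ\psi_{Tx}=\psi_x\circ g_x,\qquad |g_x(z)|\le e^{-3\chi}|z|,\qquad \|Dg_x(0)^{-1}\|\le C.
\end{equation}

By \cite{LS} and \cite{LY}, there is a measurable partition $\eta_0$ with the following properties. Almost every atom $\eta_0(x)$ is a bounded neighbourhood of $x$ in $W^u(x)$. The partitions $\eta_l=T^{-l}\eta_0$ increase with $l$, and $H(\eta_1\mid\eta_0)=h$. The $\sigma$-algebra $\bigcap_{l\in\Z}\sigma(\eta_l)$ is the Pinsker $\sigma$-algebra.

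We call the atoms \emph{plaques}. For a plaque $I$, let $\mu_I$ be its conditional probability, and let $\|F\|_I$ be the oscillation $\sup F-\inf F$ on $\supp\mu_I$. We discard a null set so that every point considered lies in the support of all its conditional measures.

For some $l_0$, the set of $y$ with $T^{-l_0}\eta_0(y)\subset\psi_{T^{-l_0}y}(\B)$ has positive measure. By the ergodic theorem, for almost every $x$ there are $l'=l-o(l)$ with $T^{l'}\eta_l(x)\subset\psi_{T^{l'}x}(\B)$. In particular, for large $l$,
\begin{equation}\label{eq:small}
\eta_l(x)\subset\psi_x(e^{-2\chi l}\B)\subset B(x,e^{-\chi l}).
\end{equation}

\subsection{Finite-dimensional spaces of phases}
Let $\cH$ be the real Banach space of continuous functions on $\overline\B$ that are holomorphic inside, real on real points, and zero at $0$. We give it the supremum norm. Through $\psi_x$, we view its elements as functions on the disc at $x$.

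The operators $F\mapsto F\circ g_x$ form a measurable cocycle of injective compact contractions of this separable space. We apply the multiplicative ergodic theorem of Lian and Lu \cite{LL}. For each $R>0$ such that $-R$ is not an exponent, it gives an invariant splitting
$$
\cH=\cE_x\oplus\mathcal F_x
$$
with tempered projection $\Pi_x$ onto $\cE_x$. The space $\cE_x$ is finite-dimensional, and the cocycle on it is invertible with exponents greater than $-R$. The norm of the cocycle on $\mathcal F_x$ has exponent less than $-R$. Consequently $\cE_x$ consists of the functions having a backward orbit with norms $O(e^{Rl})$.

By means of its backward orbit, each element of $\cE_x$ extends to $W^u(x)$. Let $V_x$ be the space of their restrictions to $\eta_0(x)$, modulo almost everywhere constant functions. Then $\|\cdot\|_{\eta_0(x)}$ is a norm on $V_x$.

\begin{lemma}\label{lem:spaces}
The following hold almost everywhere.
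\begin{enumerate}
\item[(a)] $V_x$ depends only on $\eta_0(x)$. Restriction to $\eta_1(x)$, followed by composition with $T^{-1}$, is an isomorphism $V_x\to V_{Tx}$.
\item[(b)] For all large $l$ and all $v\in V_x$,
$$e^{-Rl}\|v\|_{\eta_0(x)}\le\|v\|_{\eta_l(x)}\le e^{-\chi l}\|v\|_{\eta_0(x)}.$$
\item[(c)] $\sup_{F\in\cH,\,\|F\|\le1}\|F-\Pi_xF\|_{\eta_l(x)}=o(e^{-Rl})$.
\item[(d)] The function $\lambda(x)=\log\sup_{v\ne0}\|v\|_{\eta_0(x)}/\|v\|_{\eta_1(x)}$ is integrable. (Put $\lambda=0$ if $V_x=0$.)
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $R_0<R$ such that the exponents on $\cE_x$ exceed $-R_0$.

(a) Let $p\in\cE_x$ and $y\in\eta_0(x)$. Put $l^+=\lceil(1+\varepsilon)l\rceil$, where $(1+\varepsilon)R_0<R$. The backward orbits of $x$ and $y$ approach each other exponentially, while the discs have subexponential size. By \eqref{eq:discs}, for large $l$,
$$
T^{l-l^+}\psi_{T^{-l}y}(\overline\B)\subset\psi_{T^{-l^+}x}(\B).
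$$
So $p-p(y)$ has a backward orbit along the discs of $y$, with norms $O(e^{R_0l^+})$. Thus $p-p(y)\in\cE_y$, and by symmetry $V_x=V_y$. The map $V_x\to V_{Tx}$ is onto. Hence $\dim V_x$ does not increase along orbits and is almost everywhere a constant $q$. This proves (a).

(b) Let $|\cdot|_x$ be the quotient norm on $V_x$ induced by $\cH$. The upper bound follows from \eqref{eq:small}, the Schwarz lemma and equivalence of norms. For the lower bound, note that the inverse of the $l$-step cocycle on $V$ has quotient norm at most $e^{R_0l}$ for large $l$. The norms $|\cdot|_y$ and $\|\cdot\|_{\eta_0(y)}$ are uniformly comparable on a set of positive measure. The orbit of $x$ visits this set at a time $l'\ge l$ with $l'=l+o(l)$. Therefore
$$\|v\|_{\eta_l(x)}\ge\|v\|_{\eta_{l'}(x)}\ge C^{-1}e^{-R_0l'}|v|_x.$$

(c) Use the exponent bound on $\mathcal F_x$ and the inclusion preceding \eqref{eq:small}.

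(d) Let $\varrho(x)\ge0$ be the logarithm of the ratio of the volumes of the unit balls of $\|\cdot\|_{\eta_1(x)}$ and $\|\cdot\|_{\eta_0(x)}$ in $V_x$. By (b), its Birkhoff sums are eventually at most $qRl$, so $\varrho$ is integrable. By convexity, $\lambda\le\varrho+C$.
\end{proof}

For $K\ge1$ and $\mathbf c\in\R^K$, put
$$
G_{\mathbf c}=\sum_{i=0}^{K-1}c_i\,\theta\cdot\Phi\circ T^{-i}.
$$
After subtracting its value at $x$, we regard it as an element of $\cH$ on the disc at $x$. With the same convention, \eqref{eq:discs} gives
\begin{equation}\label{eq:past}
\|\theta'\cdot\Phi\circ T^{-i}\|\le C|\theta'|e^{-3\chi i}\qquad(i\ge0,\ \theta'\in\R^{d_1+d_2}).
\end{equation}

\begin{lemma}\label{lem:lower}
Suppose that $\theta$ is not linearly recurrent, and fix $K$. For almost every $x$ there are $R,\kappa,l_0>0$ such that
$$
\|G_{\mathbf c}+H\|_{\eta_l(x)}\ge e^{-(R+1)l}
$$
whenever $l\ge l_0$, $|\mathbf c|=1$, and $H\in\cH$ satisfies $\|H\|\le\kappa$.
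\end{lemma}

\begin{proof}
By Lemma \ref{lem:spaces}(b),(c), it suffices to find $R$ for which $\mathbf c\mapsto\Pi_xG_{\mathbf c}\in V_x$ is injective. The same estimates identify its kernel with
$$\{\mathbf c:\|G_{\mathbf c}\|_{\eta_l(x)}=o(e^{-Rl})\}.$$
These subspaces decrease with $R$. Suppose that some $\mathbf c\ne0$ belongs to all of them.

Work in the local ring of real analytic germs at $x$ in $W^u(x)$, with maximal ideal $\mathfrak m$. Let $\mathcal I_x$ be the ideal of germs that vanish $\mu_x^u$-almost everywhere near $x$. Then $\Pi_xG_{\mathbf c}\in\mathcal I_x$ for every $R$. If the lowest homogeneous term of $F\in\cH$ has degree $i$, the last bound in \eqref{eq:discs} shows that $F$ has exponent at least $-Ci$. Hence $\mathcal F_x\subset\mathfrak m^{\lfloor R/C\rfloor}$. By Krull's intersection theorem,
$$G_{\mathbf c}\in\bigcap_i(\mathcal I_x+\mathfrak m^i)=\mathcal I_x.$$
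This is a relation \eqref{eq:rec}, which can occur only on a null set.
\end{proof}

\section{Conditional measures and the flattening theorem}\label{sec:tools}

Given $A,r,n$, call a real function \emph{admissible at $x$} if it is $C^r$ on $B(x,e^{-\chi n})$ and its derivatives of orders $1,\dots,r$ are bounded there by $e^{An}$. Derivatives are measured in a fixed finite atlas near $\Lambda$.

\begin{theorem}\label{th:flat}
Let $A\ge1$ and $\vartheta,\tau\in(0,1]$. There are $\epsilon>0$, $r\ge1$ and, for large $n$, sets $\Omega_n$ with $\mu(\Omega_n)>1-\tau$, such that the following holds. Let $x\in\Omega_n$ and $I=\eta_n(x)$, and let $E\subset\Omega_n$ be measurable. Then \eqref{eq:small} holds with $l=n$, and, for functions $F$ admissible at $x$:
\begin{enumerate}
\item[(a)] those with $|\int_E\e(F)\,d\mu_I|\ge e^{-\epsilon n}$ can be divided into at most $e^{\vartheta n}$ classes, with $\|F-F'\|_I\le1$ within each class;
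\item[(b)] $\|F\|_{\eta_{2n}(x)}\le e^{-\chi n}\|F\|_I+1$;
\item[(c)] if $\mu_I(E)\ge e^{-\epsilon n}$ and $|F|\le u$ on $E\cap I$, where $u\ge1$, then $|F|\le e^{\vartheta n}u$ on $\supp\mu_I$.
\end{enumerate}
\end{theorem}

The second tool replaces local product structure. In its statement, $Z$ is the reference plaque, and $\cB$ is a set of future itineraries.

\begin{proposition}\label{pro:compare}
Put $C_0=d+h+3$. Given $A\ge1$ and $\delta,c_0\in(0,1)$, there is $\epsilon_2>0$ with the following property. Let $\epsilon>0$, let $n$ be large, and set
$$
n'=\lceil\delta n\rceil,\qquad t=2n+n',\qquad\rho=e^{-\epsilon n}.
$$
For every set $X$ with $\mu(X)\ge2c_0/5$, there exist:
\begin{itemize}
\item an atom $S$ of $\eta_n$ and a family $\cA$ of atoms of $\eta_t$ in $S$, of total $\mu_S$-measure at least $\rho e^{-C_0n'}$;
\item a finite set $\cB$, and a measure $\nu$ of mass at most one on a disjoint union $Z=\bigsqcup_{\beta\in\cB}Z_\beta$;
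\item for each $\alpha\in\cA$, a set $\cB_\alpha\subset\cB$ with $|\cB_\alpha|\ge\rho|\cB|$ and disjoint sets $X_{\alpha,\beta}\subset\alpha\cap X$, such that
$$\mu_\alpha(X_{\alpha,\beta})\ge\rho/|\cB|,\qquad\nu(Z_\beta)\ge\rho/|\cB|\qquad(\beta\in\cB_\alpha).$$
\end{itemize}
Moreover, let $|\zeta|\le e^{A(n+1)}$. For $0\le j<n$, let $F_j$ be a real lift of $\zeta\cdot\Phi\circ T^j$ to the unstable manifold containing $S$. There are real functions $F_j^\alpha$ on $Z$ such that:
\begin{enumerate}
\item[(a)] $|F_j(x)-F_j^\alpha(z)|\le e^{-n}$ for $\beta\in\cB_\alpha$, $x\in X_{\alpha,\beta}$ and $z\in Z_\beta$;
\item[(b)] the functions $F=\sum_ja_jF_j^\alpha$, with $\alpha\in\cA$ and $|a_j|\le1$, that satisfy $|\int\e(F)\,d\nu|\ge e^{-\epsilon_2n}$ can be divided into at most $e^{n'}$ classes, within which all differences have oscillation at most $1$ on $Z$.
\end{enumerate}
\end{proposition}

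\section{Reduction of Fourier decay to the flattening theorem}\label{sec:reduction}

We prove Theorem \ref{th:main}, assuming the results of Section \ref{sec:tools}. Suppose that $\theta$ is not linearly recurrent, but $|\widehat{\Phi_*\mu}(\zeta)|\ge c_0\in(0,1)$ along a sequence with $|\zeta|\to\infty$ and $\zeta/|\zeta|\to\theta$.

\step{Step 1: Choice of the parameters.} They are chosen in the following order.

(i) Put $k=d+1$ and $K=\lceil20k/c_0\rceil$. Lemma \ref{lem:lower} gives a set $\mathcal G$ with $\mu(\mathcal G)>1-c_0/50$ and constants $\kappa,l_0>0$, $C_1\ge1$, such that
\begin{equation}\label{eq:G}
\|G_{\mathbf c}+H\|_{\eta_l(x)}\ge e^{-C_1l/3}
\qquad(x\in\mathcal G,\ l\ge l_0,\ |\mathbf c|=1,\ \|H\|\le\kappa).
\end{equation}
With $C$ from \eqref{eq:past}, choose $m$ such that $kC\sum_{l\ge1}e^{-3\chi lm}\le\kappa/2$.

(ii) For an integer $D_1$, put $A=(C_1+4)D_1$ and $R_1=\lceil2A/\chi\rceil$. Since $k>d$, we can fix $D_1$ so large that
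\begin{equation}\label{eq:count}
\binom{D_1+k}{k}>\binom{R_1+d}{d}.
\end{equation}

(iii) Apply Theorem \ref{th:flat} with $A+1$, $\vartheta=\frac14\min(\chi,1/D_1)$ and $\tau=c_0/100$. Denote its output by $\epsilon_1,r_1,\Omega_n$.

(iv) Choose $\delta\in(0,1/2)$ with $(C_0+k+2)\delta<\epsilon_1$. Let $\epsilon_2$ be given by Proposition \ref{pro:compare}.

(v) Choose $\delta_1>0$ small in terms of all previous constants, and then $\epsilon>0$ small in terms of those and $\delta_1$.

Finally, take $\zeta$ far along the sequence and define $n$ by $e^{An}\le|\zeta|<e^{A(n+1)}$. Put $J=\lfloor\delta_1n\rfloor$, and let $n',t,\rho$ be as in Proposition \ref{pro:compare}.

\step{Step 2: Riesz products.} Choose $u_0$ with $\int\cos2\pi(\zeta\cdot\Phi-u_0)\,d\mu\ge c_0$. By invariance, the inequality
\begin{equation}\label{eq:bias}
\sum_{j=0}^{J-1}\cos2\pi\bigl(\zeta\cdot\Phi(T^jx)-u_0\bigr)\ge c_0J/2
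\end{equation}
holds on a set of measure at least $c_0/2$. Let $X$ consist of the points $x\in\Omega_n\cap\Omega_t$ that satisfy \eqref{eq:bias} and have $T^jx\notin\mathcal G$ for at most $c_0J/40$ indices $0\le j<J$. Then $\mu(X)\ge2c_0/5$, and we apply Proposition \ref{pro:compare}.

Fix $\alpha\in\cA$ and write $\varphi_j=\cos2\pi(F_j^\alpha-u_0)$. The set $\bigcup_{\beta\in\cB_\alpha}Z_\beta$ has $\nu$-measure at least $\rho^2$. On it, $\sum_{j<J}\varphi_j\ge c_0J/3$. Put $\varkappa=c_0/12$ and
$$
P_j=\prod_{\substack{0\le i\le j\\ i\equiv j\ (\mathrm{mod}\ m)}}(1+\varkappa\varphi_i),\qquad W_j=\int P_j\,d\nu,
$$
where $P_j=1$ for $j<0$. Apply Jensen's inequality on the set just described, and use $\log(1+\varkappa u)\ge\varkappa u-\varkappa^2$ for $|u|\le1$. This gives
$$
\sum_{j=0}^{J-1}\log\frac{W_j}{W_{j-m}}
=\sum_{j=J-m}^{J-1}\log\frac{W_j}{\nu(Z)}
\ge2m\log\rho+\frac{\varkappa c_0J}3-\varkappa^2J\ge\frac{\varkappa c_0J}5.
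$$
We have $W_j/W_{j-m}=1+\varkappa w_j$, where $w_j=W_{j-m}^{-1}\int\varphi_jP_{j-m}\,d\nu\le1$. Hence $w_j\ge c_0/10$ for at least $c_0J/10$ indices $j$. Call these indices \emph{biased}.

Expand $\varphi_jP_{j-m}$ into exponentials. The absolute values of the coefficients sum to at most $2^J$, and $W_{j-m}\ge2^{-J}\rho^2$. So for every biased $j$ there are $a_l\in\{0,\pm1\}$ with
\begin{equation}\label{eq:resonant}
\Bigl|\int\e\Bigl(F_j^\alpha+\sum_{1\le l\le j/m}a_lF^\alpha_{j-lm}\Bigr)d\nu\Bigr|
\ge\frac{c_0}{10}4^{-J}\rho^2\ge e^{-\epsilon_2n}.
\end{equation}

Pick $x_\alpha\in\alpha\cap X$. The windows $(j_*-K,j_*]$, $0\le j_*<J+K$, cover every biased index $K$ times. Discard those with $j_*\ge J$ or $T^{j_*}x_\alpha\notin\mathcal G$; there are at most $c_0J/20$ of them. The remaining windows contain, with multiplicity, at least $Kc_0J/20\ge kJ$ biased indices. Thus one of them contains $k$ distinct biased indices $j_1,\dots,j_k$.

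\step{Step 3: Many plaques have the same image up to translation.} To each $\alpha$ we have attached $j_*$, the indices $j_i$, and the coefficients $a_{i,l}$ from \eqref{eq:resonant}. Attach also the classes, in Proposition \ref{pro:compare}(b), of the $k$ phases in \eqref{eq:resonant}. There are at most $J^{k+1}3^{kJ}e^{kn'}$ possible data. So they are constant on a subfamily $\cA'$ with
\begin{equation}\label{eq:Aprime}
\mu_S\bigl(\textstyle\bigcup\cA'\bigr)\ge e^{-(C_0+k+1)n'}.
\end{equation}

Fix $x_*\in S\cap X$ and extend the lifts $F_j$ from $S$ to the ball $B(x_*,3e^{-\chi n})$. On this ball define $\Psi=(\Psi_1,\dots,\Psi_k)$ by
$$
\Psi_i=\frac1{|\zeta|}\Bigl(F_{j_i}+\sum_la_{i,l}F_{j_i-lm}\Bigr)+\text{const},\qquad\Psi(x_*)=0.
$$
For a polynomial $P$ on $\R^k$ of degree at most $D_1$, put $\|P\|=\max_\gamma|\partial^\gamma P(0)|$. Derivatives of $T^j$ of any fixed order are $O(e^{CJ})$ on our ball. Since $\delta_1$ is small, $|\Psi|\le1$, and
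\begin{equation}\label{eq:deriv}
\|P(\Psi+v)\|_{C^{\max(r_1,R_1)}}\le e^{\chi n}\|P\|\qquad(|v|\le1).
\end{equation}

Let $\alpha\in\cA'$ and $\mathbf c\in\R^k$ with $|\mathbf c|=1$. On the disc at $T^{j_*}x_\alpha$, the function $\mathbf c\cdot\Psi\circ T^{-j_*}$ equals $G_{\mathbf c'}+H$ up to a constant, with $|\mathbf c'|=1$. Here $H$ collects the terms with $l\ge1$ and the error from $\zeta/|\zeta|-\theta$. By \eqref{eq:past} and the choice of $m$, we have $\|H\|\le\kappa$. As $t\le3n$, \eqref{eq:G} gives
\begin{equation}\label{eq:nondeg}
\|\mathbf c\cdot\Psi\|_\alpha\ge e^{-C_1n}.
\end{equation}

Fix one member of $\cA'$ and form its transported version of $\Psi$, using the functions $F_j^\alpha$. Let $B(\beta)$ be its value at a chosen point of $Z_\beta$. The classes are constant on $\cA'$, so Proposition \ref{pro:compare}(a),(b) give
\begin{equation}\label{eq:additive}
\Psi(x')-\Psi(x)=B(\beta')-B(\beta)+O(e^{-An})
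\end{equation}
for all $\alpha\in\cA'$, $\beta,\beta'\in\cB_\alpha$, $x\in X_{\alpha,\beta}$ and $x'\in X_{\alpha,\beta'}$.

\step{Step 4: The translations span.} Choose $\alpha\in\cA'$ at random, with probability proportional to $\mu_S(\alpha)$. Call $(\beta,\beta')$ \emph{popular} if it lies in $\cB_\alpha^2$ with probability at least $\rho^3$. The expected number of unpopular pairs in $\cB_\alpha^2$ is at most $\rho^3|\cB|^2$, whereas $|\cB_\alpha|^2\ge\rho^2|\cB|^2$. Hence there are $\alpha_1\in\cA'$ and $\beta_0\in\cB_{\alpha_1}$ such that $(\beta_0,\beta')$ is popular for at least half of the $\beta'\in\cB_{\alpha_1}$. Let $\mathcal V$ be the set of the corresponding vectors $B(\beta')-B(\beta_0)$. We claim that
\begin{equation}\label{eq:span}
\max_{v\in\mathcal V}|\mathbf c\cdot v|\ge\tfrac12e^{-(C_1+2)n}\qquad\text{for every }|\mathbf c|=1.
\end{equation}

Suppose this fails for $\mathbf c$. Pick $x_1\in X_{\alpha_1,\beta_0}$ and put $F=e^{(C_1+2)n}\mathbf c\cdot(\Psi-\Psi(x_1))$. By \eqref{eq:additive}, $|F|\le1$ on a subset of $\alpha_1\cap X$ of $\mu_{\alpha_1}$-measure at least $\rho^2/2$. Theorem \ref{th:flat}(c), at time $t$, gives $|F|\le e^{\vartheta t}\le e^{3n/4}$ on $\supp\mu_{\alpha_1}$. This contradicts \eqref{eq:nondeg}.

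\step{Step 5: The auxiliary polynomial.} On polynomials of degree at most $D_1$, define the norm
$$
\cN(P)=\sup_{\supp\mu_S}|P\circ\Psi|+e^{-An}\|P\|.
$$
We first show that
\begin{equation}\label{eq:translate}
\cN\bigl(P(\cdot+v)\bigr)\le Ce^{\vartheta n}\cN(P)\qquad(v\in\mathcal V).
\end{equation}
Assume $\cN(P)=1$ and put $F=P(\Psi+v)$, where $v=B(\beta')-B(\beta_0)$. Then $\|P\|\le e^{An}$, so by \eqref{eq:deriv}, $F$ is admissible at every point of $S$.

Consider any $\alpha\in\cA'$ with $\beta_0,\beta'\in\cB_\alpha$. Take $x\in X_{\alpha,\beta_0}$ and $x'\in X_{\alpha,\beta'}$. By \eqref{eq:additive},
$$|F(x)|\le|P(\Psi(x'))|+Ce^{-An}\|P\|\le C.$$
Since $\alpha\subset\eta_{2n}(x)$, Theorem \ref{th:flat}(b) gives $|F|\le C+e^{-\chi n}\|F\|_S$ on $\alpha\cap X$. By popularity and \eqref{eq:Aprime}, the union of these sets $\alpha\cap X$ has $\mu_S$-measure at least
$$\rho^5e^{-(C_0+k+1)n'}\ge e^{-\epsilon_1n}.$$
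Theorem \ref{th:flat}(c) now yields
$$
\sup_{\supp\mu_S}|F|\le e^{\vartheta n}\Bigl(C+2e^{-\chi n}\sup_{\supp\mu_S}|F|\Bigr).
$$
As $\vartheta<\chi$, this proves \eqref{eq:translate}.

Let $\Delta_vP=P(\cdot+v)-P$. On our space of polynomials,
$$\partial_v=\sum_{l=1}^{D_1}\frac{(-1)^{l-1}}l\Delta_v^l.$$
Thus $\cN(\partial_vP)\le Ce^{n/4}\cN(P)$ for $v\in\mathcal V$. By \eqref{eq:span}, the convex hull of $\pm\mathcal V$ contains the ball of radius $\frac12e^{-(C_1+2)n}$ about $0$. Each coordinate derivative therefore has operator norm at most $e^{(C_1+3)n}$ for $\cN$. Since $\Psi(x_*)=0$, we conclude that
\begin{equation}\label{eq:final}
\|P\|\le\max_\gamma\cN(\partial^\gamma P)\le e^{(C_1+3)D_1n}\cN(P).
\end{equation}

By \eqref{eq:count}, there is $P$ with $\|P\|=1$ such that $P\circ\Psi$ vanishes to order $R_1$ at $x_*$. Since $S\subset B(x_*,e^{-\chi n})$, Taylor's theorem and \eqref{eq:deriv} give
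$$\cN(P)\le Ce^{\chi n-\chi R_1n}+e^{-An}\le2e^{-(C_1+4)D_1n}.$$
This contradicts \eqref{eq:final}, and proves Theorem \ref{th:main}.\qed

\section{Rigidity of linear recurrences}\label{sec:rigidity}

\begin{proof}[Proof of Corollary \ref{cor:pinsker}]
By Theorem \ref{th:main}, some $\theta$ is linearly recurrent. We show that its relations extend to all plaques $\eta_l(x)$, $l\in\Z$.

The ideal $\mathcal I_x$ from the proof of Lemma \ref{lem:lower} is finitely generated. Let $Y$ be the common zero set of its generators in a small ball about $x$ in $W^u(x)$. It contains $\mu_x^u$-almost every point near $x$. After shrinking the ball, $Y$ is a finite union of connected analytic submanifolds \cite{BM}. A function analytic on the ball, with germ in $\mathcal I_x$, vanishes on every one of these submanifolds whose closure contains $x$. It therefore vanishes almost everywhere on a neighbourhood of $x$ that is independent of the function.

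Let $l(x)$ be the infimum of the $l\in\Z$ such that every combination \eqref{eq:rec} which is almost everywhere constant near $x$ is almost everywhere constant on $\eta_l(x)$. We have just shown that $l(x)<\infty$. Also $l(Tx)=l(x)-1$. By Poincar\'e recurrence, $l(x)=-\infty$ almost everywhere.

The space of relations with indices in $[0,k]$ is thus measurable for every $\sigma(\eta_l)$, hence for the Pinsker $\sigma$-algebra. For some $k$ it is nonzero on a set of positive measure. Choose a nonzero element measurably on this set, and zero elsewhere. The constant value of the chosen combination is also measurable for every $\sigma(\eta_l)$.
\end{proof}

In the remaining proofs $\Phi$ is the identity. If $d_u=1$ and $h>0$, the measures $\mu_x^u$ have no atoms. A relation \eqref{eq:rec} then holds on all of $W^u(x)$, by analyticity.

\begin{proof}[Proof of Corollary \ref{cor:henon}]
The recurrent points of a H\'enon map lie in a compact set \cite{FM}, so our standing assumptions hold in both cases. Ruelle's inequality for $T$ and $T^{-1}$ gives $d_u=1$. Write $T^j=(u_j,u_{j+1})$, lifting to $\R^2$ in the second case. Then
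\begin{equation}\label{eq:second}
u_{j+1}+bu_{j-1}=V(u_j).
\end{equation}
Suppose that some direction is linearly recurrent. Then a nontrivial combination of the $u_j$ is constant on $W^u(x)$. By Poincar\'e recurrence, for typical $x$ there is one such relation involving only indices $j>1$, and another involving only indices $j<0$.

(1) The polynomials $u_j$, $j>1$, have distinct positive degrees. So $W^u(x)$ lies in an irreducible algebraic curve. Choose a place of this curve at which $u_0$ or $u_1$ has a pole, and let $o_j$ be the order of the pole of $u_j$. If $o_1\ge o_0$, then \eqref{eq:second} gives $o_{j+1}=(\deg V)\,o_j>o_j$ for all $j\ge1$. This excludes the first relation. If $o_0>o_1$, the same argument backwards excludes the second.

(2) The complex unstable manifold is the increasing union of the discs $T^l\psi_{T^{-l}x}(\B)$. By \eqref{eq:discs}, successive discs are separated by annuli with moduli bounded below, so this union is biholomorphic to $\C$. The $u_j$ thus become entire functions, and no two consecutive ones are both constant.

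Let $o_j(r)$ be the Nevanlinna characteristic of $u_j$. For nonconstant $u_j$, the characteristic of $V\circ u_j$ divided by $o_j(r)$ tends to infinity, since $V$ is transcendental \cite{Cl}. Hence, for every $j$,
$$o_j(r)=o\bigl(\max(o_{j-1}(r),o_{j+1}(r))\bigr)\qquad(r\to\infty).$$
If $o_1\ge o_0$ along a sequence $r\to\infty$, then along it $o_1\to\infty$ and $o_{j+1}/o_j\to\infty$ for all $j\ge1$. This excludes the first relation. Otherwise the second is excluded in the same way.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:skew}]
The natural extension of $T|_{\mathcal S}$ is conjugate to the solenoid of $x\mapsto bx$. Its unstable manifolds are the dense path components. Parametrize one of them by a real lift $s$ of $x+\phi(x)$. Up to constants,
$$
\theta\cdot T^j=\theta_1b^js+\varphi\circ T^j,\qquad\varphi(x,y)=\theta_2y-\theta_1\phi(x).
$$
Suppose that \eqref{eq:rec} is constant on this leaf. Since $\varphi$ is bounded, the terms linear in $s$ cancel. By density, $\sum_jc_j\,\varphi\circ T^j$ is constant on the solenoid. Haar measure on the solenoid is mixing and fully supported, so $\varphi$ is constant. If $\theta_2=0$, then $\phi$ is constant and $f$ is affine. Otherwise $\mathcal S$ is the graph of some $a\phi+a'$. Theorem \ref{th:main} gives one implication.

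For the converse, take a non-Haar ergodic measure of positive entropy for $x\mapsto bx$, and let $\mu$ be the corresponding measure on $\mathcal S$. For some $p\ne0$, the integrals of $\e(pb^l(x+\phi(x)))$ have a constant nonzero value. If $f$ is affine, they agree in modulus with $\widehat\mu(pb^l,0)$. If $\mathcal S$ is the graph of $a\phi+a'$ with $a\ne0$, they agree in modulus with $\widehat\mu(pb^l,pb^l/a)$. If $a=0$, then $|\widehat\mu(0,\xi)|=1$ for all $\xi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:anosov}]
The conditional measures of an equilibrium state have full support, so a relation \eqref{eq:rec} holds on a whole unstable leaf. Let $L$ be the linear automorphism. On the universal cover, up to constants,
$$\theta\cdot T^j=\theta\cdot L^j(\mathrm{id}+\phi)-\theta\cdot\phi\circ T^j,$$
and $\mathrm{id}+\phi$ maps the leaf onto an affine subspace. A bounded affine function on that subspace is constant. As in the previous proof, density of the leaf and mixing force $\theta\cdot\phi$ to be constant.
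\end{proof}

\section{Comparison of unstable plaques}\label{sec:compare}

We prove Proposition \ref{pro:compare}, using Theorem \ref{th:flat}. We work at time $2n$, writing $y=T^{2n}x$. Put
$$
N=\lceil8An/\chi\rceil,\qquad D=\lceil8A/(\chi\delta)\rceil.
$$

\subsection{The jet extension}
Let $\mathcal J_y$ be the space of $D$-jets at $y$ of functions vanishing at $y$. The maps $p\mapsto p\circ T^{-1}$ form a bounded cocycle with bounded inverse. Let $\mathcal L(y)\subset\mathcal J_y$ be the sum of its Oseledets spaces with exponents at most $-\chi_{\min}$. Taking linear parts is a surjective map of cocycles $\mathcal J_y\to T_y^*M$. It therefore sends $\mathcal L(y)$ onto the annihilator of the centre-stable space $E^{cs}(y)$.

The map $T$ induces an analytic diffeomorphism on the Grassmann bundle of $\mathcal J$ over a neighbourhood of $\Lambda$. The section $y\mapsto\hat y=(y,\mathcal L(y))$ lifts $\mu$ to an isomorphic, compactly supported invariant measure. We identify the two measure spaces.

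Let $\hat\eta_l$ be the plaque partitions of the lifted system. Then $H(\hat\eta_1\mid\hat\eta_0)=h$. Apply Theorem \ref{th:flat} to this system with $(A+1)/\delta$, $\vartheta=1$ and $\tau=c_0/100$. Denote its output by $\hat\epsilon,\hat r,\hat\Omega_l$, and set $\epsilon_2=\delta\hat\epsilon$.

\subsection{Itineraries}
For a partition $\cP$, write $\cP^{[i,j)}=\bigvee_{i\le l<j}T^{-l}\cP$.

\begin{lemma}\label{lem:partition}
Let $\varepsilon>0$. There is a countable partition $\cP$ of finite entropy such that $\eta_0\vee\cP$ refines $\eta_1$, $\hat\eta_0\vee\cP$ refines $\hat\eta_1$, and the following holds. For almost every $y$ there is $C(y)$ such that, for every $l$ and every $y'\in\cP^{[0,l)}(y)$,
$$
d(T^iy,T^iy')\le C(y)\bigl(e^{\varepsilon i}d(y,y')+e^{-\chi(l-i)}\bigr)\qquad(0\le i<l).
$$
\end{lemma}

\begin{proof}
Within each atom of $\eta_0$, number the atoms of $\eta_1$ in decreasing order of conditional measure. The logarithm of this number has integral at most $h$, so its level sets form a partition of finite entropy. Do the same for $\hat\eta$.

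Next take Lyapunov charts with parameter much smaller than $\varepsilon$ and $\chi$, and a Pesin block with return time $r(y)$. Ma\~n\'e's lemma \cite[Lemma 2]{Ma} gives a partition of finite entropy subordinate to any diameter bound with integrable logarithm. By Kac's formula, we may require diameter at most $C^{-1}e^{-Cr(y)}$ at points $y$ of the block. Let $\cP$ be the join of the three partitions. For $C$ large, $T^iy'$ stays in the chart of $T^iy$ from the first visit to the block until time $l$.

In these charts, split the displacement into unstable and centre-stable components. Once the unstable component dominates, it continues to dominate and grows by at least $e^\chi$ at each step. Since it stays in the charts, it is then $O(e^{-\chi(l-i)})$. Before that, the displacement grows by at most $e^\varepsilon$ per step. The time before the first visit affects only $C(y)$.
\end{proof}

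Fix $\cP$ with $\varepsilon=\chi^2\delta/(16A)$. Partition $\Lambda$ into $O(e^{d\chi n'})$ cubes of diameter at most $e^{-\chi n'}$, using grids in a fixed finite atlas. Let $Q(y)$ be the intersection of the cube containing $y$ with $\cP^{[0,n')}(y)$. Put $\beta(y)=\cP^{[n',n'+N)}(y)$. We call $y,y'$ \emph{matched} if $Q(y)=Q(y')$ and $\beta(y)=\beta(y')$. Set
$$\rho_0=\rho^{1/11},\qquad b=e^{-hN}.$$

\begin{lemma}\label{lem:labels}
There are families $\mathcal Q,\cB$ with $|\mathcal Q|\le e^{(C_0-1)n'}$ and $|\cB|\le1/(\rho_0b)$ such that, with probability tending to one, $Q(y)\in\mathcal Q$, $\beta(y)\in\cB$, and
\begin{equation}\label{eq:labels}
\mu_\alpha(\beta(y))\le b/\rho_0,\qquad\mu_\alpha(Q(y))\ge\rho_0
\end{equation}
for both $\alpha=\eta_{n'}(y)$ and $\alpha=\hat\eta_{n'}(y)$.
\end{lemma}

\begin{proof}
The cardinality bounds follow from the Shannon--McMillan--Breiman theorem and $h_\mu(T,\cP)\le h$. Next, $\eta_{n'}(y)\cap\beta(y)\subset\eta_{n'+N}(y)$. The first inequality in \eqref{eq:labels} thus follows from the ergodic theorem for the information function of $\eta_1$ given $\eta_0$. The same argument applies to $\hat\eta$.

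For the second inequality, $\eta_0\vee\cP^{[0,n')}$ refines $\eta_{n'}$, so
$$
H(\cP^{[0,n')}\mid\eta_{n'})=H(\cP^{[0,n')}\mid\eta_0)-hn'\le H(\cP^{[0,n')})-hn'=o(n).
$$
The same holds for $\hat\eta$. By Markov's inequality, $\cP^{[0,n')}(y)$ has $\mu_\alpha$-measure at least $\rho_0^{1/2}$ with probability tending to one.

Two typical points in one atom of $\eta_0$ or $\hat\eta_0$ lie on the same unstable manifold in $M$. Their $l$-th preimages are therefore within $e^{-\chi l}$ for large $l$. By invariance, for most $\alpha$, all but $o(1)$ of the mass of $\mu_\alpha$ lies in a bounded number of cubes. Up to mass $o(1)$, the measure $\mu_\alpha$ is thus carried by $O(\rho_0^{-1/2})$ cells $Q$. Those of measure less than $\rho_0$ carry mass $o(1)$.
\end{proof}

\subsection{Transport of phases}
Choose a compact set $\Lambda_0$ with $\mu(\Lambda_0)>1-c_0/100$ on which $E^{cs}(y)$, $\mathcal L(y)$ and $D\psi_y(0)$ are continuous. We also require that, on $\Lambda_0$, the constant in Lemma \ref{lem:partition} is bounded and
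$$\|p\circ T^{-i}\|\le Ce^{-\chi i}\|p\|\qquad(p\in\mathcal L(y),\ i\ge0),$$
where the norms are those of jets. Let $Y_n$ be the set of $y\in\Lambda_0\cap\hat\Omega_{n'}$ that satisfy the conclusions of Lemma \ref{lem:labels}, and \eqref{eq:small} with $l=n'$. For large $n$, $\mu(Y_n)>1-c_0/30$.

\begin{lemma}\label{lem:transport}
Let $y,z\in Y_n$ be matched, with $n$ large. There is a map $\sigma$ from a neighbourhood of $\hat z$ of fixed size to $\frac12\B\cap\R^{d_u}$, with uniformly bounded $C^{\hat r}$ norm, such that
$$
|\psi_y^{-1}(y')-\sigma(\hat z')|\le e^{-3An}
$$
for every matched pair $y'\in\eta_{n'}(y)\cap Y_n$, $z'\in\hat\eta_{n'}(z)\cap Y_n$.
\end{lemma}

\begin{proof}
Using a smooth metric, identify jets with polynomials in exponential coordinates. For a matched pair $y',z'\in Y_n$, Lemma \ref{lem:partition} gives
$$d(T^iy',T^iz')\le Ce^{-\chi n'/2}\qquad(0\le i\le N/2).$$
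Let $p\in\mathcal L(z')$, and let $p_i$ be the jet of $p\circ T^{-i}$ at $T^iz'$. By Taylor's theorem,
$$|p_i(T^iy')-p_{i+1}(T^{i+1}y')|\le C\|p_i\|\,d(T^iy',T^iz')^{D+1}.$$
Summing up to time $N/2$, we obtain
\begin{equation}\label{eq:vanish}
|p(y')|\le C\|p\|\bigl(e^{-\chi N/2}+e^{-D\chi n'/2}\bigr)\le C\|p\|e^{-4An}.
\end{equation}

Near $\hat z$, choose smooth sections $p^1,\dots,p^{d_u}$ of the tautological bundle whose linear parts at $\hat z$ form an orthonormal basis of the annihilator of $E^{cs}(z)$. By compactness they can be chosen with uniform bounds. For $w$ near $\hat z$ and small real $u$, put
$$\Gamma(w,u)=\bigl(p^i(w)(\psi_y(u))\bigr)_{i\le d_u}.$$
As $n\to\infty$ we have $d(y,z)\to0$. Hence $\Gamma(\hat z,0)\to0$, and $\partial_u\Gamma(\hat z,0)$ is uniformly invertible, because $E^u$ and $E^{cs}$ are uniformly transverse on $\Lambda_0$. The implicit function theorem gives $\sigma$ with
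$$|u-\sigma(w)|\le C|\Gamma(w,u)|$$
on a neighbourhood of $(\hat z,0)$ of fixed size. Both plaques are exponentially small, so we may take $w=\hat z'$ and $u=\psi_y^{-1}(y')$. Since $p^i(\hat z')\in\mathcal L(z')$, the result follows from \eqref{eq:vanish}.
\end{proof}

\subsection{Proof of Proposition \ref{pro:compare}}
Put $Y=Y_n\cap T^{2n}X$, so that $\mu(Y)\ge c_0/3$. By the bound on $|\mathcal Q|$, there is a cell $Q$ with
$$\mu(Q)\ge e^{-C_0n'},\qquad\mu(Y\cap Q)\ge c_0\mu(Q)/4.$$
For an atom $\alpha$ of $\eta_{n'}$ or of $\hat\eta_{n'}$, define
$$
\mathsf N(\alpha)=\{\beta\in\cB:\mu_\alpha(Y\cap Q\cap\beta)\ge\rho_0^3b\}.
$$
By \eqref{eq:labels}, the atoms of either partition that meet $Y\cap Q$ have total measure at most $\mu(Q)/\rho_0$. So the points $y\in Y\cap Q$ with $\beta(y)\notin\mathsf N(\eta_{n'}(y))$ have measure at most
$$(\mu(Q)/\rho_0)\,|\cB|\,\rho_0^3b\le\rho_0\mu(Q).$$
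The same holds for $\hat\eta$. Remove both sets from $Y\cap Q$, and call the remainder $Y'$. For large $n$, $\mu(Y')\ge\rho_0\mu(Q)$.

For each $\beta$ and either partition, \eqref{eq:labels} shows that the atoms with $\beta\in\mathsf N(\alpha)$ have total measure at least $(\rho_0/b)\mu(Y'\cap\beta)$. By the Cauchy--Schwarz inequality,
$$
\iint\bigl|\mathsf N(\eta_{n'}(y))\cap\mathsf N(\hat\eta_{n'}(z))\bigr|\,d\mu(y)\,d\mu(z)
\ge\frac{\rho_0^2}{b^2}\,\frac{\mu(Y')^2}{|\cB|}\ge\frac{\rho_0^5\mu(Q)^2}b.
$$
Hence there is an atom $\hat\alpha$ of $\hat\eta_{n'}$ for which the integral in $y$ is at least $\rho_0^6\mu(Q)/b$. Put $\cB_\alpha=\mathsf N(\alpha)\cap\mathsf N(\hat\alpha)$. Atoms $\alpha$ with $|\cB_\alpha|<\rho_0^8/b$ contribute at most $\rho_0^7\mu(Q)/b$ to this integral. Since always $|\cB_\alpha|\le1/(\rho_0b)$, the remaining atoms have total measure at least $\rho_0^8\mu(Q)$.

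Pull the remaining atoms back by $T^{2n}$. Choose an atom $S$ of $\eta_n$ in which their conditional measure is at least the average, and let $\cA$ consist of those contained in $S$. Identifying an atom with its pullback, set
$$
X_{\alpha,\beta}=T^{-2n}(\alpha\cap Y\cap Q\cap\beta),\qquad Z_\beta=\hat\alpha\cap Y\cap Q\cap\beta,\qquad\nu=\mu_{\hat\alpha}|_Z.
$$
All the stated size bounds follow from $\rho_0^8/b\le|\cB|\le1/(\rho_0b)$ and $\rho=\rho_0^{11}$.

For each $\alpha\in\cA$, choose a matched pair $y\in\alpha\cap Y$, $z\in Z$. With $\sigma$ from Lemma \ref{lem:transport}, define
$$
F_j^\alpha=F_j\circ T^{-2n}\circ\psi_y\circ\sigma.
$$
By \eqref{eq:past}, the function $F_j\circ T^{-2n}\circ\psi_y$ is holomorphic on $\B$ with oscillation $O(|\zeta|)$. Lemma \ref{lem:transport} therefore gives (a). The combinations in (b) have derivatives up to order $\hat r$ bounded by $Cn|\zeta|\le e^{(A+1)n}$. They are admissible for the lifted system at time $n'$, at any fixed point of $Z$. Theorem \ref{th:flat}(a), with $E=Z$, gives (b).\qed

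\section{Flattening theorem}\label{sec:flat}

\begin{proof}[Proof of Theorem \ref{th:flat}]
Fix $R>A+2$ as in Section \ref{sec:prelim}, and $r$ with $\chi r>A+2$. Let $q=\dim V_x$.

\step{Step 1: Reduction to a finite-dimensional space.} Let $F$ be admissible at $x$. Let $F_1\in\cH$ be the Taylor polynomial of degree $r-1$ of $F\circ\psi_x-F(x)$, so that $\|F_1\|\le Ce^{An}$. By \eqref{eq:small} and Lemma \ref{lem:spaces}(c), the function $v=\Pi_xF_1$ satisfies
\begin{equation}\label{eq:approx}
\|F-v\|_I\le e^{-n},\qquad\|v\|_I\le e^{An},
\end{equation}
once $n$ exceeds a threshold depending only on $x$. On $I$, it belongs to the space $V=V_{T^nx}\circ T^n$, which depends only on $I$.

We require points of $\Omega_n$ to satisfy \eqref{eq:small} with $l=n$, and \eqref{eq:approx} for all admissible $F$. We also require Lemma \ref{lem:spaces}(b) at $T^nx$ for all $l\ge n$. These conditions remove a set of measure $o(1)$, and they imply (b).

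Call $v\in V$ \emph{resonant} if $\|v\|_I\le e^{An}$ and $|\int_E\e(v)\,d\mu_I|\ge\frac12e^{-\epsilon n}$. We shall take $\epsilon<1/2$. To prove (a), it then suffices to bound by $e^{\vartheta n}$ the cardinality of every set $\mathcal R$ of resonant elements whose mutual distances exceed $1/4$. We may assume $q\ge1$.

\step{Step 2: Regular steps.} Let $c_*>0$ be a small absolute constant, fixed in Step 3. For an integer $L$, put
$$
\omega(y)=\sup_{w\in V_y\setminus\{0\}}\frac{\|w\|_{\eta_L(y)}}{\|w\|_{\eta_0(y)}}\le1,\qquad\lambda_L(y)=\sum_{l=0}^{L-1}\lambda(T^ly).
$$
Call $y$ \emph{regular} if, with $U=\eta_0(y)$,
\begin{equation}\label{eq:regular}
\begin{gathered}
\iint|w(z)-w(z')|\,d\mu_U\,d\mu_U\ge\kappa\|w\|_U\quad\text{for all }w\in V_y,\\
\int\omega\,d\mu_U\le c_*\kappa,\qquad\lambda_L(y)\le\log C_*.
\end{gathered}
\end{equation}
The double integral is a norm on $V_y$, and $\omega\to0$ almost everywhere as $L\to\infty$. So, given $\varsigma>0$, we can choose $\kappa\in(0,1)$, then $L$, then $C_*$, so that the irregular points have measure at most $\varsigma$.

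Put $s=\lceil(A+1)n/(\chi L)\rceil$. A point $x'$ determines a path of plaques $I_i=\eta_{n+iL}(x')$, $0\le i\le s$. Call step $i<s$ regular if $T^{n+iL}x'$ is regular. Define the cost of the path by
$$
\sum_{i\text{ irregular}}q\bigl(2+\lambda_L(T^{n+iL}x')\bigr).
$$
Its expectation is at most $qsL\sup_{\mu(W)\le\varsigma}\int_W(2+\lambda)\,d\mu$. Here $sL\le2(A+1)n/\chi$ for large $n$. By Lemma \ref{lem:spaces}(d), we can fix $\varsigma$ so that the expectation is at most $\tau\vartheta n/8$. As the last condition on $\Omega_n$, we require cost at most $\vartheta n/4$. By Markov's inequality, $\mu(\Omega_n)>1-\tau$ for large $n$. Regularity and cost depend only on the path.

\step{Step 3: Quiet steps.} Fix linear representatives for the elements of $V$. For a plaque $U$ on a path starting at $I$, and $v\in V$, put
$$
m_U(v)=\int_E\e(v)\,d\mu_U,\qquad\cM_U(v)=\sup_{w\in V}\frac{|m_U(v+w)|}{1+\|w\|_U}\le1.
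$$
Write $U'$ for a random successor of $U$, and $\E$ for expectation under $\mu_U$. Since $m_U=\E\,m_{U'}$ and $\|w\|_{U'}\le\|w\|_U$, we have $\cM_U\le\E\,\cM_{U'}$.

If $\|w\|_U\le1$ and $w_U$ denotes the mean of $w$ on $U$, then
\begin{equation}\label{eq:bernstein}
|m_U(v+w)-\e(w_U)m_U(v)|\le C\|w\|_U\,\cM_U(v)
\end{equation}
with an absolute constant. Indeed, for $w\neq0$, the function
$$f(u)=m_U\bigl(v+u(w-w_U)/\|w\|_U\bigr)$$
is the Fourier transform of a measure on $[-1,1]$, and $|f(u)|\le(1+|u|)\cM_U(v)$. It equals its convolution with a fixed Schwartz function. Hence $|f'|\le C\cM_U(v)$ on $[0,1]$, which gives \eqref{eq:bernstein}.

Let $\gamma>0$ be small. Say that $v$ is \emph{quiet} at $U$ if $\cM_U(v)>0$ and
$$\E\,\cM_{U'}(v)^2\le(1+\gamma^2)\cM_U(v)^2.$$
Put $r_0=1/(4C_*)$. We claim that $c_*$, and later $\gamma$, can be chosen so that at a regular step,
\begin{equation}\label{eq:gap}
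v,v'\text{ quiet at }U\quad\text{and}\quad\|v-v'\|_U\le\tfrac14
\quad\Longrightarrow\quad\|v-v'\|_U\le r_0.
\end{equation}
In the proof of this claim, $C$ is absolute, and $\omega$ is evaluated at the time of $U$.

First let $v$ be quiet, and divide $m$ and $\cM$ by $\cM_U(v)$. Since $\E\,\cM_{U'}\ge1$, we have $\E(\cM_{U'}-1)^2\le\gamma^2$. Let $w$ attain the supremum defining $\cM_U(v)$, and put $a=\|w\|_U$. Then
$$
1+a=|m_U(v+w)|\le\E\bigl[(1+\omega a)\cM_{U'}\bigr]\le1+\gamma+a(c_*\kappa+\gamma).
$$
Thus $a\le2\gamma$, and \eqref{eq:bernstein} gives $|m_U(v)|\ge1-C\gamma$. It follows that
\begin{equation}\label{eq:variance}
\E|m_{U'}(v)-m_U(v)|^2=\E|m_{U'}(v)|^2-|m_U(v)|^2\le C\gamma.
\end{equation}

Now let $v,v'$ be as in \eqref{eq:gap}, normalized so that $\cM_U(v')\le\cM_U(v)=1$. Put $w=v'-v$ and $a=\|w\|_U$. Apply \eqref{eq:bernstein} on each $U'$, and \eqref{eq:variance} to both $v$ and $v'$. Since $w$ oscillates by at most $\omega a$ on $U'$, we get
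$$
\E\bigl|\e(w)m_U(v)-m_U(v')\bigr|\le C\sqrt\gamma+Cc_*\kappa a.
$$
Compare this at two independent points of $U$. We have $|m_U(v)|\ge1/2$, and $|\e(u)-\e(u')|\ge4|u-u'|$ for $|u-u'|\le1/2$. The first condition in \eqref{eq:regular} then gives
$$\kappa a\le C\sqrt\gamma+Cc_*\kappa a.$$
Fix $c_*=\min(1/4,1/(2C))$. Then $a\le2C\sqrt\gamma/\kappa$, and \eqref{eq:gap} holds for small $\gamma$.

\step{Step 4: Counting.} Let $\epsilon'>0$ be small. Fix a path containing a point of $E$, and a set of at most $\epsilon'n$ steps. Consider the $v\in\mathcal R$ that are quiet along this path outside that set.

At $I_s$, these $v$ have norm at most $e^{-\chi sL}e^{An}\le e^{-n}$, so they form one class of diameter at most $r_0$. Now move backwards along the path. Suppose that a class has $I_{i+1}$-diameter at most $r_0$. Its $I_i$-diameter is at most $e^{\lambda_L}r_0$. It therefore splits into at most
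$$(1+4e^{\lambda_L})^q\le e^{q(2+\lambda_L)}$$
classes of $I_i$-diameter at most $r_0$. If the step is regular and all our $v$ are quiet there, the $I_i$-diameter is at most $C_*r_0=1/4$. By \eqref{eq:gap}, no splitting is then needed.

We reach $I_0=I$ with at most $e^{\vartheta n/4}(e^2C_*)^{q\epsilon'n}$ classes, each containing at most one element of $\mathcal R$. Fix $\epsilon'$ so small that
$$(e^2C_*)^{q\epsilon'n}\sum_{l\le\epsilon'n}\binom sl\le e^{\vartheta n/4}.$$
Then, on any path meeting $E$, at most $e^{\vartheta n/2}$ elements of $\mathcal R$ have at most $\epsilon'n$ non-quiet steps.

Conversely, fix $v\in\mathcal R$, and let $N_i$ count its non-quiet steps before step $i$. By the definition of quietness,
$$\cM_{I_i}(v)^2(1+\gamma^2)^{-N_i}$$
is a submartingale. It starts at a value at least $\frac14e^{-2\epsilon n}$, is bounded by one, and ends at zero on paths that miss $E$. Choose $\epsilon$ with $2\epsilon<\epsilon'\log(1+\gamma^2)$ and $\epsilon<\vartheta/5$. The paths that meet $E$ and have $N_s\le\epsilon'n$ then have measure at least
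$$\tfrac14e^{-2\epsilon n}-(1+\gamma^2)^{-\epsilon'n}\ge\tfrac18e^{-2\epsilon n}.$$
Summing over $v$ gives $|\mathcal R|\le8e^{2\epsilon n+\vartheta n/2}\le e^{\vartheta n}$. This proves (a).

\step{Step 5: Proof of (c).} Apply the preceding steps with $\vartheta/3$ in place of $\vartheta$. They give an exponent $\epsilon_0<\vartheta/3$, and we take $\epsilon=\epsilon_0/2$. Parts (a) and (b) remain true. Dividing $F$ by $u$, we may assume that $|F|\le1$ on $E\cap I$. Then
$$
\int_{-1/4}^{1/4}(1-4|\xi|)\int_E\e(\xi F)\,d\mu_I\,d\xi
=\frac14\int_E\Bigl(\frac{\sin(\pi F/4)}{\pi F/4}\Bigr)^2d\mu_I\ge\frac15e^{-\epsilon n}.
$$
So the $\xi\in[-1/4,1/4]$ with $|\int_E\e(\xi F)\,d\mu_I|\ge e^{-\epsilon_0n}$ form a set of length at least $e^{-\epsilon_0n}$. By (a), this set is covered by $e^{\vartheta n/3}$ sets of diameter at most $1/\|F\|_I$. Hence $\|F\|_I\le e^{2\vartheta n/3}$, and (c) follows.
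\end{proof}

\end{document}
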